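\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{propo}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\Par}{{\sf P}_*}
\newcommand{\ve}{\varepsilon}
\newcommand{\de}{\,{\rm d}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\cA}{\mathcal A}
\newcommand{\Var}{\operatorname{Var}}

\title[Exact optimization in subexponential time]{Exact optimization on random graphs and spin glasses in subexponential time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that extremal cuts of random graphs can be found exactly in subexponential time. For every $\ve>0$, an algorithm with running time $O(e^{\ve n})$ finds all maximum cuts and all minimum bisections of $G(n,p)$ with high probability, provided $p\le 1/2$ and $np$ exceeds a constant depending on $\ve$. The same algorithm finds the ground state of the Sherrington--Kirkpatrick model. The proof uses the recently established absence of an overlap gap in that model to join \emph{every} near-optimal configuration to the origin through near-maximizers of a TAP free energy. The algorithm follows all of these paths by Newton's method.
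\end{abstract}

\maketitle

\section{Introduction}

Random instances are the usual testing ground for hard optimization problems, and extremal cuts of graphs are a basic example. One asks what the optimal value is, and whether an optimal solution can be found. The first question is now well understood. Dembo, Montanari and Sen \cite{DMS} proved that for $G_n\sim G(n,d/n)$, with high probability,
\[
\frac{{\sf MaxCut}(G_n)}{n}=\frac d4+\Par\sqrt{\frac d4}+o_d(\sqrt d),
\]
where $\Par\approx 0.763$ is the ground state energy of the Sherrington--Kirkpatrick (SK) model. The minimum bisection obeys the same formula with a minus sign. Sen \cite{Sen} derived these results from a general comparison between sparse and Gaussian optimization problems. Variational formulas at fixed degree have been obtained more recently \cite{OAI,Pan}.

This paper concerns the second question. Building on an idea of Subag \cite{Sub2}, Montanari \cite{Mon} gave a polynomial time algorithm which reaches energy $(1-\ve)\Par$ in the SK model, assuming that the model has no overlap gap; see also \cite{EMS,JSS}. Such algorithms are not known to come near the optimal solution. There are exponentially many nearly orthogonal configurations of nearly optimal energy \cite{CHL}, and the output may be any of them. To our knowledge, all previous guarantees for solving {\sf MaxCut} exactly on $G(n,1/2)$, or on $G(n,d/n)$ with large $d$, are of the form $e^{cn}$ with $c$ bounded away from zero, as for the worst-case algorithm of Williams \cite{Wil}. In the worst case this is unavoidable under the exponential time hypothesis \cite{IPZ}. We show that random instances are easier.

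\begin{thm}\label{thm:cut}
For every $\ve>0$ there exist $d_0$ and a deterministic algorithm with running time $O(e^{\ve n})$ such that the following holds. If $d_0/n\le p\le1/2$ and $G_n\sim G(n,p)$, then with high probability the algorithm, given $G_n$ and $p$, returns all maximum cuts, all maximum bisections and all minimum bisections of $G_n$.
\end{thm}

An event holds with high probability (w.h.p.) if its probability tends to one as $n\to\infty$. Theorem \ref{thm:cut} is a consequence of a general result, which lists all near-maximizers of a random quadratic form. We use the normalized inner product $\ip uv=n^{-1}\sum_iu_iv_i$ and the norm $|u|=\ip uu^{1/2}$. For a symmetric matrix $W$, with operator norm $\|W\|$, set
\[
h_W(u)=\tfrac12\ip u{Wu},\qquad \Sigma_n=\{-1,1\}^n .
\]

\begin{definition}
A random symmetric $n\times n$ matrix $W$ is \emph{$d$-Wigner} if its entries $\{W_{ij}:i\le j\}$ are independent and centered, $\E W_{ii}^2\le2/n$, and for $i<j$,
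\[
\E W_{ij}^2=\frac1n,\qquad \E|W_{ij}|^3\le\frac1{n\sqrt d}.
\]
A symmetric matrix $V$ is \emph{$\delta$-close} to $W$ if $\operatorname{rank}(V-W)\le\delta n$ and $\sum_{i,j}|V_{ij}-W_{ij}|\le\delta n$.
\end{definition}

The GOE matrix, which has Gaussian entries and $\E W_{ii}^2=2/n$, is $d$-Wigner for every fixed $d$ once $n$ is large. It defines the SK model, and $\max_{\Sigma_n}h_W\to\Par$ in probability. The notion of closeness allows us to remove the high degree vertices of a sparse graph.

\begin{thm}\label{thm:list}
Fix $\ve>0$ and $K\ge3$. There exist $d_0,\delta>0$ and a deterministic algorithm with running time $O(e^{\ve n})$ such that for any $d_0$-Wigner matrix $W$, the following holds w.h.p. On every input $V$ which is $\delta$-close to $W$ and satisfies $\|V\|\le K$, the algorithm outputs a list containing every $\sigma\in\Sigma_n$ with $h_W(\sigma)\ge\Par-\delta$.
\end{thm}

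The algorithm searches the solid cube $[-1,1]^n$, starting from its center. To describe the function which guides it, we recall the Parisi formula. For a nonnegative, nondecreasing, right-continuous and integrable function $\gamma$ on $[0,1)$, let $\Phi_\gamma$ solve
\begin{equation}\label{eq:pde}
\partial_t\Phi_\gamma+\tfrac12\big(\partial_y^2\Phi_\gamma+\gamma(t)(\partial_y\Phi_\gamma)^2\big)=0,\qquad\Phi_\gamma(1,y)=|y|,
\end{equation}
and put $\mathcal P(\gamma)=\Phi_\gamma(0,0)-\frac12\int_0^1t\gamma(t)\de t$. Then $\Par=\min_\gamma\mathcal P(\gamma)$ \cite{AC}, and the minimizer $\gamma_*$ is unique \cite{CHL}. We rely on the following property.
\begin{itemize}
\item[(NOG)] The function $\gamma_*$ is strictly increasing on $[0,1)$.
\end{itemize}
This is the zero temperature form of the hypothesis of \cite{Mon}. Lopatto \cite{Lop} recently proved its analogue at positive temperature, and H.-B.~Chen \cite{Che} proved (NOG) itself. We use it as a black box, at one point of Section \ref{sec:chain}. A reader who prefers not to rely on these preprints may read our results as conditional on (NOG).

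For $a\in[-1,1]$ and $m\in[-1,1]^n$, define
\[
\Lambda_\gamma(t,a)=\inf_{y\in\R}\{\Phi_\gamma(t,y)-ay\},\qquad
T_\gamma(m)=\frac1n\sum_i\Lambda_\gamma(|m|^2,m_i)-\frac12\int_{|m|^2}^1t\gamma(t)\de t .
\]
We drop the subscript when $\gamma=\gamma_*$, and call $F_W=h_W+T$ the \emph{TAP free energy}. Note that $F_W(0)=\Par$, and that $F_W=h_W$ on $\Sigma_n$.

\begin{definition}
Let $\eta\in(0,1/4)$, $r>0$ and $J=\lceil\max(8/r^2,1/\eta)\rceil$. An \emph{$(\eta,r)$-chain to $\sigma\in\Sigma_n$} is a sequence $0=m^0,m^1,\dots,m^J$ in $[-1,1]^n$ such that
\[
|m^j|^2\le1-\eta\quad\text{and}\quad|m^j-m^{j-1}|\le r\quad(1\le j\le J),\qquad|\sigma-m^J|^2\le4\eta .
\]
\end{definition}

Our second main result says that no near-optimal configuration is hidden behind a barrier of $F_W$.

\begin{thm}\label{thm:chain}
Let $W$ be a GOE matrix. For all $\eta\in(0,1/4)$ and $r,\zeta>0$ there exist $\zeta'>0$ and a finite set $\cA\subset[-1,1]$ such that w.h.p., every $\sigma\in\Sigma_n$ with $h_W(\sigma)\ge\Par-\zeta'$ has an $(\eta,r)$-chain in $\cA^n$ on which $F_W\ge\Par-\zeta$.
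\end{thm}

The next proposition transfers this statement to sparse matrices, and collects the other facts needed by the algorithm. Fix $K\ge3$. We say that a property of $V$ holds \emph{robustly} if there are $d_0,\delta>0$ such that for any $d_0$-Wigner matrix $W$, w.h.p.\ it holds for all $V$ which are $\delta$-close to $W$ and satisfy $\|V\|\le K$. Finitely many robust properties hold robustly together.

\begin{propo}\label{prop:robust}
\begin{itemize}
\item[(a)] For every $\zeta>0$, robustly $\max_{[-1,1]^n}F_V\le\Par+\zeta$.
\item[(b)] For all $\ve,r>0$ there is $\zeta>0$ such that robustly, every $r$-separated subset of $\{F_V\ge\Par-\zeta\}$ has at most $e^{\ve n}$ points.
\item[(c)] For all $\eta\in(0,1/4)$ and $r,\zeta>0$ there is $\zeta'>0$ such that robustly, every $\sigma\in\Sigma_n$ with $h_V(\sigma)\ge\Par-\zeta'$ has an $(\eta,r)$-chain on which $F_V\ge\Par-\zeta$.
\item[(d)] There is a universal constant $C_0$ such that for every $\nu>0$ and every finite $\mathcal D\subset\R$, the following holds robustly. For all diagonal matrices $\Delta$ with entries in $\mathcal D$, the matrix $V-\Delta$ has at most $C_0\nu n$ eigenvalues in $[-\nu,\nu]$.
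\end{itemize}
\end{propo}

By (b) and (c), it suffices to explore a set of small metric entropy, moving outwards from the origin. A ball in $\R^n$ is too large to search exhaustively, so it is not obvious how to take even one step. Here (a) and (d) are used. Near-maximizers of $F_V$ approximately solve a smooth system of equations, whose linearization is well conditioned outside a subspace of small dimension. We enumerate that subspace and apply Newton's method in the remaining directions.

\begin{remark}
The algorithm uses linear algebra and evaluates the functions $\Lambda$, $\partial_y\Phi$ and $\partial_y^2\Phi$. Every step tolerates errors of a fixed size depending on $\ve$ and $K$. These functions can therefore be supplied as finite tables, and finite precision arithmetic suffices.
\end{remark}

Section \ref{sec:examples} gives applications and discusses related work, and Section \ref{sec:exproofs} proves the applications. Theorem \ref{thm:chain}, Proposition \ref{prop:robust} and Theorem \ref{thm:list} are proved in Sections \ref{sec:chain}, \ref{sec:robust} and \ref{sec:list}, respectively. Constants denoted by $C$ do not depend on $n$ and may vary from one occurrence to the next.

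\section{Examples}\label{sec:examples}

\subsection{Extremal cuts of Erd\H os--R\'enyi graphs}
Theorem \ref{thm:cut} covers both dense and sparse graphs. If $np\to\infty$ and $p\le1/2$, it gives running time $O(e^{\ve n})$ for every $\ve>0$. This includes the uniformly random graph $G(n,1/2)$. For $G(n,d/n)$, it shows that the exponent of the running time tends to zero as $d\to\infty$. Since all optimal solutions are listed, the algorithm also counts them.

\subsection{The Sherrington--Kirkpatrick model}
Let $Z_\beta=\sum_\sigma e^{\beta nh_W(\sigma)}$, and recall that the Gibbs measure gives mass $e^{\beta nh_W(\sigma)}/Z_\beta$ to $\sigma$.

\begin{coro}\label{cor:sk}
Let $W$ be a GOE matrix and $\ve>0$. W.h.p., the ground states of $h_W$ can be found in time $O(e^{\ve n})$. There is also $\beta_0=\beta_0(\ve)$ such that for $\beta\ge\beta_0$, in the same time, one can compute $Z_\beta$ with relative error $e^{-n}$ and sample from the Gibbs measure with error $e^{-n}$ in total variation.
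\end{coro}

\subsection{Min bisection in the stochastic block model}
Give $n$ vertices independent uniform labels in $\{-1,1\}$. Join two vertices with probability $a/n$ if their labels agree, and with probability $b/n$ otherwise. The large degree asymptotics of the bisection width in block models were studied in \cite{Sen}. Below the detection threshold we can find the bisection itself.

\begin{coro}\label{cor:sbm}
For every $\ve>0$ there is $d_0$ such that if $a+b\ge2d_0$ and $(a-b)^2<2(a+b)$, then w.h.p.\ all minimum bisections of this graph can be found in time $O(e^{\ve n})$.
\end{coro}

\subsection{Related work and open problems}
The function $F_W$ is the generalized TAP free energy of Chen, Panchenko and Subag \cite{CPS}, with the order parameter fixed at $\gamma_*$. A function of this form is also the potential in the algorithm of Jekel, Sandhu and Shi \cite{JSS}. Lemma \ref{lem:band} below is a version of an upper bound in \cite{CPS}, and it uses Subag's observation \cite{Sub1} that orthogonal replicas improve concentration. These works identify ancestors of typical Gibbs samples, or construct one path from the origin to a near-optimal configuration. The new points here are that every near-optimal configuration ends such a path, and that all paths can be followed.

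The remainder in Guerra's identity \cite{Gue} is central to Talagrand's proof of the Parisi formula \cite{Tal}. We apply it to a set of configurations which depends on the disorder. Lemma \ref{lem:compare} extends the comparison argument of \cite{DMS,Sen} to max-min problems. Exhaustive search of a low dimensional eigenspace is familiar from algorithms for unique games \cite{ABS}.

Our algorithm does not certify optimality. There is evidence that certifying any bound better than the spectral one takes nearly exponential time \cite{BKW}. Huang and Sellke \cite{HS} showed that polynomials of degree $o(n)$ cannot find strictly stable local maxima of the SK model. This is consistent with Theorem \ref{thm:list}, since $\delta$ depends on $\ve$. The method does not apply to models with an overlap gap, such as those of \cite{CGPR}.

We obtain no explicit rate, and it would be interesting to reach time $\exp(n^{1-c})$. We also leave open whether the exponent vanishes at a fixed degree, and whether simulated annealing achieves the same running time.

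\section{Proofs of Examples}\label{sec:exproofs}

\begin{proof}[Proof of Theorem \ref{thm:cut}]
Let $A$ be the adjacency matrix and $d=np(1-p)$. Then $W=-(A-\E A)/\sqrt d$ and $-W$ are $d$-Wigner. The size of the cut defined by $\sigma$ is
\[
\frac{|E(G_n)|}2+\frac{pn}4-\frac p4\Big(\sum_i\sigma_i\Big)^2+\frac{n\sqrt d}2\,h_W(\sigma).
\]
Let $\mathcal B=\{\sigma:|\sum_i\sigma_i|\le1\}$. Every maximum cut and every maximum bisection satisfies $h_W(\sigma)\ge\max_{\mathcal B}h_W$. Minimum bisections satisfy the same inequality with $-W$ in place of $W$.

For a GOE matrix, the maximizer over $\Sigma_n$ is uniformly distributed up to sign, so w.h.p.\ it is within $n^{2/3}$ flips of $\mathcal B$. The maximum over $\mathcal B$ therefore tends to $\Par$. By Lemma \ref{lem:compare} below, for any $\delta>0$ and large $d$, w.h.p.\ $\max_{\mathcal B}h_{\pm W}\ge\Par-\delta$.

It remains to supply the input $V$. Form $A'$ by deleting all edges at vertices of degree greater than $2np$, and let $V=-(A'-\E A)/\sqrt d$. Let $Y$ be the sum of the degrees of these vertices. We claim that $Y\le n$ w.h.p. If $np\ge\log^2n$, then $Y=0$ w.h.p. Otherwise, use $Y\le4\sum_v(\deg v-\frac32np)_+$. The last sum has mean at most $n/8$ for large $d$ by Chernoff's bound, and variance $O(n\log^2n)$ by the Efron--Stein inequality. This proves the claim.

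It follows that at most $n/(2np)$ vertices are treated, and that $V$ is $2d^{-1/2}$-close to $W$. By \cite[Theorem 1.1]{LLV}, w.h.p., deleting edges at no more than $10n/(np)$ vertices so that all degrees are at most $2np$ yields $\|A'-\E A\|\le C\sqrt{np}$, with $C$ universal. Thus $\|V\|$ is bounded by a universal constant. Apply Theorem \ref{thm:list} to $V$ and $-V$, and evaluate the objective on the two lists.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:sk}]
Apply Theorem \ref{thm:list} with $V=W$ and $K=3$. W.h.p.\ $\max h_W\ge\Par-\delta/2$, so the list contains the ground states. For $\beta\ge4/\delta$, its complement has Gibbs mass at most $2^ne^{-\beta\delta n/2}\le e^{-n}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:sbm}]
When $(a-b)^2<2(a+b)$, the block model is contiguous to $G(n,(a+b)/2n)$ \cite{MNS}. The success of the algorithm in Theorem \ref{thm:cut} is a property of the graph, so it holds w.h.p.\ in both models.
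\end{proof}

\section{Proof of Theorem \ref{thm:chain}}\label{sec:chain}

In this section $W$ is a GOE matrix, so $h_W$ is a centered Gaussian process with covariance $\ip uv^2/(2n)$. We use the following standard properties of \eqref{eq:pde}; see \cite{AC,CHL}.
\begin{itemize}
\item[(P1)] $\Phi_\gamma$ is uniformly continuous, $\Phi_\gamma(t,y)-|y|$ is bounded, and $\Phi_\gamma(t,\cdot)$ is even, convex and $1$-Lipschitz. Also $\|\Phi_\gamma-\Phi_{\gamma'}\|_\infty\le\|\gamma-\gamma'\|_{L^1}$.
\item[(P2)] On $[0,1-\eta]\times\R$, the derivatives $\partial_y^2\Phi$ and $\partial_y^3\Phi$ are bounded. Hence on this set $\Phi$ is Lipschitz and $\partial_y\Phi$ is uniformly continuous.
\end{itemize}
By (P1), $\Lambda_\gamma$ is continuous on $[0,1]\times[-1,1]$ and concave in its second argument. Therefore $T_\gamma$ is bounded and uniformly continuous for $|\cdot|$, uniformly in $n$, and $|T_\gamma-T|\le2\|\gamma-\gamma_*\|_{L^1}$. Convex duality gives
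\begin{equation}\label{eq:dual}
\Phi_\gamma(t,y)=\max_{|a|\le1}\{ay+\Lambda_\gamma(t,a)\},
\end{equation}
and for $t<1$ the unique maximizer is $a=\partial_y\Phi_\gamma(t,y)$.

We need Guerra's interpolation for an arbitrary finite nonempty set $S\subset\R^n$ and an arbitrary function $U:S\to\R$. Fix
\[
\tau>0,\qquad0=q_0<\dots<q_k=Q,\qquad0=\gamma_{-1}<\gamma_0\le\dots\le\gamma_k=\beta,
\]
and let $\gamma=\gamma_l$ on $[q_l,q_{l+1})$. We call such a $\gamma$ a step function. Step functions on $[0,1)$ approximate $\gamma_*$ in $L^1$. Let $g_0,\dots,g_{k-1}$ be independent standard Gaussian vectors, and let $z=\sum_l\sqrt{q_{l+1}-q_l}\,g_l$. For $0\le s\le\tau$, put
\begin{gather*}
H_s(x)=n\Big\{U(x)+\sqrt s\,h_W(x)+\sqrt{\tau-s}\,\ip zx-\frac{s\beta}4(|x|^2-Q)^2\Big\},\\
Y_k=\frac1\beta\log\sum_{x\in S}e^{\beta H_s(x)},\qquad Y_l=\frac1{\gamma_l}\log\E_{g_l}e^{\gamma_lY_{l+1}},\qquad\varphi(s)=\frac1n\E Y_0 .
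\end{gather*}
Let $\mathbb Q_s$ be the law of $(W,g_0,\dots,g_{k-1},x)$ whose density, with respect to the product of the Gaussian and counting measures, is
\begin{equation}\label{eq:density}
\exp\Big(\beta H_s(x)-\sum_{l=0}^k(\gamma_l-\gamma_{l-1})Y_l\Big).
\end{equation}
Thus $g_l$ is tilted by $e^{\gamma_l(Y_{l+1}-Y_l)}$, and $x$ is then drawn from the Gibbs measure. Let $\mathcal G_l$ be generated by $W,g_0,\dots,g_{l-1}$. Define
\[
e_l(s)=\E_{\mathbb Q_s}\big(\ip x{x'}-q_l\big)^2,
\]
where $x,x'$ are conditionally independent copies given $\mathcal G_l$.

\begin{lemma}[Guerra's identity \cite{Gue}]\label{lem:guerra}
For $0<s<\tau$,
\[
\varphi'(s)=-\frac12\int_0^Qt\gamma(t)\de t-\frac14\sum_{l=0}^k(\gamma_l-\gamma_{l-1})e_l(s).
\]
\end{lemma}

Consider the special case $\tau=1$, $S=\prod_iS_i$ with $|S_i|\le N$, and $U(x)=n^{-1}\sum_iu_i(x_i)$. Suppose that $\Psi_i$ solves the equation in \eqref{eq:pde} on $[0,Q]$, with $\Psi_i(Q,y)\ge\max_{a\in S_i}\{ay+u_i(a)\}$. At $s=0$ the recursion defining $Y_l$ acts on each coordinate separately, and it is the Cole--Hopf solution of that equation. Hence
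\begin{equation}\label{eq:start}
\varphi(0)\le\frac1n\sum_i\Psi_i(0,0)+\frac{\log N}\beta .
\end{equation}
Integrating the identity gives
\begin{equation}\label{eq:bound}
\E\max_{x\in S}\Big\{h_W(x)+U(x)-\frac\beta4(|x|^2-Q)^2\Big\}\le\frac1n\sum_i\Psi_i(0,0)-\frac12\int_0^Qt\gamma(t)\de t+\frac{\log N}\beta .
\end{equation}

Let $\mu$ be a probability measure on $\Sigma_n$ with mean $m$, and let $\sigma,\sigma'$ be independent samples from it. The overlap $\ip\sigma{\sigma'}$ has mean $|m|^2$. Expanding around $m$ shows that its variance is
\begin{equation}\label{eq:var}
v(\mu)=2\E_\mu\ip m{\sigma-m}^2+\E_\mu\ip{\sigma-m}{\sigma'-m}^2 .
\end{equation}

\begin{lemma}\label{lem:band}
For every $\zeta>0$ there is $\alpha>0$ such that w.h.p., every probability measure $\mu$ on $\Sigma_n$ with $v(\mu)\le\alpha$ and mean $m$ satisfies $\E_\mu h_W(\sigma)\le F_W(m)+\zeta$.
\end{lemma}

We first deduce the theorem from these two lemmas. The idea is to run the interpolation on the near-optimal configurations which have no chain. On this set the remainder cannot be small, so the maximum over the set lies strictly below $\Par$.

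\begin{proof}[Proof of Theorem \ref{thm:chain}]
We may assume $\zeta<1$, and it suffices to find chains on which $F_W\ge\Par-4\zeta$. Let $\alpha$ be given by Lemma \ref{lem:band}. Divide $(0,1-2\eta)$ into $J$ consecutive open intervals $I_1,\dots,I_J$ of equal length, which is at most $\min(r^2/8,\eta)$. Call a chain to $\sigma$ \emph{strict} if
\[
|m^j|^2\le1-\tfrac32\eta,\qquad|m^j-m^{j-1}|^2\le\tfrac12r^2,\qquad|\sigma-m^J|^2\le\tfrac72\eta .
\]

\emph{Step 1: a small remainder produces a chain.} We claim that there is $\alpha_1=\alpha_1(\eta,r,\alpha)>0$ with the following property. Take $S\subset\Sigma_n$ and $Q=1$ in the interpolation. Suppose that for some $s$ there are indices $l_j$ such that
\[
t_j:=q_{l_j}\in I_j\quad(1\le j\le J),\qquad\sum_je_{l_j}(s)\le\alpha_1 .
\]
Then there are measures $\mu_1,\dots,\mu_J$ on $S$, with $v(\mu_j)\le\alpha$, whose means form a strict chain to some point of $S$.

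To see this, work under $\mathbb Q_s$. Let $\mu_j$ be the conditional law of $x$ given $\mathcal G_{l_j}$, let $m^j$ be its mean, and put $m^{J+1}=x$. Then
\[
e_{l_j}(s)=\E\big[(|m^j|^2-t_j)^2+v(\mu_j)\big].
\]
Since $(m^j)$ is a martingale, Jensen's inequality and \eqref{eq:var} give
\[
\E\ip{m^j}{m^{j+1}-m^j}^2\le\E\ip{m^j}{x-m^j}^2\le e_{l_j}(s).
\]
Hence there is a realization for which
\[
\sum_{j=1}^J\Big[(|m^j|^2-t_j)^2+v(\mu_j)+\ip{m^j}{m^{j+1}-m^j}^2\Big]\le2\alpha_1 .
\]
Put $m^0=0$, $t_0=0$ and $t_{J+1}=1$. For this realization and $0\le j\le J$,
\[
|m^{j+1}-m^j|^2=|m^{j+1}|^2-|m^j|^2-2\ip{m^j}{m^{j+1}-m^j}\le t_{j+1}-t_j+4\sqrt{2\alpha_1}.
\]
We have $t_{j+1}-t_j\le r^2/4$ for $j<J$, and $1-3\eta\le t_J\le1-2\eta$. The claim follows for small $\alpha_1$.

\emph{Step 2: the exceptional set.} Put $\tau=\zeta^2/36$ and write $W=\sqrt{1-\tau}\,W'+\sqrt\tau\,W''$, where $W',W''$ are independent GOE matrices. W.h.p.\ all three have norm at most $3$, and then
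\begin{equation}\label{eq:near}
|h_W-h_{W'}|\le3\sqrt\tau=\zeta/2\quad\text{on }[-1,1]^n .
\end{equation}
Let $S$ be the set of $\sigma\in\Sigma_n$ which satisfy $h_{W'}(\sigma)\ge\Par-\zeta$, but have no strict chain on which $F_{W'}\ge\Par-2\zeta$. This set depends only on $W'$.

Suppose that the conclusion of Lemma \ref{lem:band} holds for $W'$. Then the mean $m$ of any measure $\mu$ on $S$ with $v(\mu)\le\alpha$ satisfies $F_{W'}(m)\ge\Par-2\zeta$. By the definition of $S$, the conclusion of Step 1 is impossible for this set, and so is its hypothesis.

We now use (NOG). Convergence of monotone functions in $L^1$ implies convergence at continuity points. So there is $\kappa>0$ such that every step function close enough to $\gamma_*$ has jumps of total size at least $\kappa$ in each $I_j$. Fix such a $\gamma$, and a large $\beta$, with
\[
\mathcal P(\gamma)+\frac{\log2}\beta\le\Par+\frac{\tau\kappa\alpha_1}{16}.
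\]
If $S$ is nonempty, then in any interpolation on $S$ with this $\gamma$, and for every $s$,
\begin{equation}\label{eq:remainder}
\sum_l(\gamma_l-\gamma_{l-1})e_l(s)\ge\kappa\sum_{j=1}^J\min_{l:\,q_l\in I_j}e_l(s)\ge\kappa\alpha_1 .
\end{equation}

\emph{Step 3: the maximum over $S$.} Let $\psi(W')$ be the value of $Y_0/n$ obtained from the set $\Sigma_n$ and the Hamiltonian $n\{\sqrt{1-\tau}\,h_{W'}(x)+\sqrt\tau\ip zx\}$. This is the point $s=1-\tau$ of the interpolation of total length $1$ with $U=0$. By Lemma \ref{lem:guerra}, \eqref{eq:start} and Gaussian concentration, w.h.p.
\[
\psi(W')\le\Phi_\gamma(0,0)+\frac{\log2}\beta-\frac{1-\tau}2\int_0^1t\gamma(t)\de t+o(1).
\]
Now condition on $W'$, and suppose that $S$ is nonempty. Run the interpolation of length $\tau$ on $S$, with the matrix $W''$ and with $U=\sqrt{1-\tau}\,h_{W'}$. Since $S\subset\Sigma_n$, we have $\varphi(0)\le\psi(W')$. Lemma \ref{lem:guerra} and \eqref{eq:remainder} give
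\[
\E_{W''}\max_Sh_W\le\varphi(\tau)\le\psi(W')-\frac\tau2\int_0^1t\gamma(t)\de t-\frac{\tau\kappa\alpha_1}4\le\Par-\frac{3\tau\kappa\alpha_1}{16}+o(1).
\]
Put $\zeta'=\min(\zeta/2,\tau\kappa\alpha_1/8)$. By concentration in $W''$, w.h.p.\ every $\sigma\in S$ has $h_W(\sigma)<\Par-\zeta'$.

Finally, suppose that $h_W(\sigma)\ge\Par-\zeta'$. Then $\sigma\notin S$, while $h_{W'}(\sigma)\ge\Par-\zeta$ by \eqref{eq:near}. So $\sigma$ has a strict chain on which $F_{W'}\ge\Par-2\zeta$, and hence $F_W\ge\Par-3\zeta$. Round its entries to a sufficiently fine grid $\cA$ containing $0$. The result is an $(\eta,r)$-chain, and $F_W$ changes by at most $\zeta$.
\end{proof}

\subsection{Proof of Lemma \ref{lem:guerra}}
Differentiating the recursion gives $\varphi'(s)=n^{-1}\E_{\mathbb Q_s}\partial_sH_s(x)$. Let $\xi$ be one of the underlying Gaussian variables. Then $\partial_\xi Y_l=\E_{\mathbb Q_s}[\partial_\xi H_s(x)\mid\mathcal G_l]$ if $\xi$ is $\mathcal G_l$-measurable, and $\partial_\xi Y_l=0$ otherwise. Write $R_l=\ip x{x'}$ for the overlap appearing in $e_l$. Gaussian integration by parts against the density \eqref{eq:density} yields
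\begin{align*}
\frac{\E_{\mathbb Q_s}h_W(x)}{2\sqrt s}&=\frac\beta4\E|x|^4-\frac14\sum_l(\gamma_l-\gamma_{l-1})\E R_l^2,\\
\frac{\E_{\mathbb Q_s}\ip zx}{2\sqrt{\tau-s}}&=\frac{\beta Q}2\E|x|^2-\frac12\sum_l(\gamma_l-\gamma_{l-1})q_l\E R_l .
\end{align*}
Subtract the second line from the first, and include the term $-\frac\beta4\E(|x|^2-Q)^2$. Completing the squares leaves
\[
\varphi'(s)=-\frac14\Big(\beta Q^2-\sum_l(\gamma_l-\gamma_{l-1})q_l^2\Big)-\frac14\sum_l(\gamma_l-\gamma_{l-1})e_l(s).
\]
By summation by parts, the expression in the large parentheses is $2\int_0^Qt\gamma(t)\de t$.\qed

\subsection{Proof of Lemma \ref{lem:band}}
It suffices to prove the bound with $C\zeta$ in place of $\zeta$, for a universal $C$. Fix a step function $\gamma$ with $\|\gamma-\gamma_*\|_{L^1}\le\zeta$, and take $\beta\ge\max(\sup\gamma,1/\zeta)$. By Dini's theorem there is $L$ such that restricting the infimum in $\Lambda_\gamma$ to $|y|\le L$ changes it by at most $\zeta$, uniformly. Let $\cA\subset(-1,1)$ be a finite set within distance $\rho$ of every point of $[-1,1]$. We will choose $\rho$ small, and then $\alpha$.

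For $a\in\cA^n$, let $G_a$ be the supremum of $\E_\mu h_W(\sigma-m)$ over the measures $\mu$ with $v(\mu)\le\alpha$ whose mean $m$ satisfies $\|m-a\|_\infty\le\rho$. Put $q=|a|^2$ and $\Gamma(t)=\int_t^1\gamma$. Choose $|y_i|\le L$ with
\[
\Phi_\gamma(q,y_i)-a_iy_i\le\Lambda_\gamma(q,a_i)+\zeta,
\]
and set $\lambda_i=y_i+a_i\Gamma(q)$. For every admissible $\mu$,
\begin{gather*}
\E_\mu h_W(\sigma-m)=\E_\mu h_W(\sigma-a)-h_W(m-a),\qquad|\E_\mu\ip\lambda{\sigma-a}|\le(L+\Gamma(0))\rho,\\
\E_\mu\big(|\sigma-a|^2-(1-q)\big)^2=4\E_\mu\ip a{\sigma-a}^2\le C(\alpha+\rho^2),
\end{gather*}
where the last inequality uses \eqref{eq:var}. So if $\rho$ and $\alpha$ are small,
\begin{equation}\label{eq:Ga}
\E G_a\le\zeta+\E\max_{\sigma\in\Sigma_n}\Big\{h_W(\sigma-a)+\ip\lambda{\sigma-a}-\frac\beta4\big(|\sigma-a|^2-(1-q)\big)^2\Big\}.
\end{equation}

We apply \eqref{eq:bound} with $S_i=\{\pm1-a_i\}$, $Q=1-q$ and the step function $\gamma(q+\cdot)$. Direct substitution shows that
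\[
(t,y)\longmapsto\Phi_\gamma\big(t,y-a_i\Gamma(t)\big)-a_iy+\tfrac12a_i^2\Gamma(t)
\]
solves the equation in \eqref{eq:pde}, with terminal value $|y|-a_iy$. Shifting $t$ by $q$ and $y$ by $\lambda_i$ gives an admissible $\Psi_i$, with
\[
\Psi_i(0,0)=\Phi_\gamma(q,y_i)-a_iy_i-\tfrac12a_i^2\Gamma(q).
\]
Since $q\Gamma(q)+\int_q^1(t-q)\gamma(t)\de t=\int_q^1t\gamma(t)\de t$, we obtain $\E G_a\le T_\gamma(a)+3\zeta$ from \eqref{eq:Ga}.

By \eqref{eq:var}, each variable $\E_\mu h_W(\sigma-m)$ is centered Gaussian with variance at most $\alpha/(2n)$. The Gaussian concentration inequality for suprema gives
\[
\mathbb P(G_a>\E G_a+\zeta)\le e^{-n\zeta^2/\alpha}.
\]
For $\alpha<\zeta^2/\log|\cA|$, we may take a union bound over $a\in\cA^n$. Now use $\E_\mu h_W(\sigma)=h_W(m)+\E_\mu h_W(\sigma-m)$, together with $T_\gamma(a)\le T(m)+3\zeta$, which holds for small $\rho$.\qed

\section{Proof of Proposition \ref{prop:robust}}\label{sec:robust}

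We use a comparison with the GOE, and an upper bound in the Gaussian case. Both are proved at the end of the section.

\begin{lemma}\label{lem:compare}
Let $f_{a,b}$, for $a\in\mathcal I$ and $b\in\mathcal J_a$, be functions of a symmetric matrix, where the index sets are nonempty and have size at most $e^{Ln}$. Suppose that their first three derivatives in each entry are bounded by $L$. Put $M=n^{-1}\max_a\min_bf_{a,b}$. If $W$ is $d$-Wigner with $d\ge1$ fixed, and $G$ is a GOE matrix, then
\[
|\E M(W)-\E M(G)|\le C_Ld^{-1/6}+o(1),\qquad\Var M(W)\le C_L/n .
\]
The constant $C_L$ and the term $o(1)$ depend only on $L$, $d$ and $n$, and $C_L$ only on $L$.
\end{lemma}

\begin{lemma}\label{lem:field}
Let $G$ be a GOE matrix, and let $g$ be an independent standard Gaussian vector. There is a universal $C_1$ such that for every $\theta\ge0$ and every finite $\cA\subset[-1,1]$,
\[
\limsup_{n\to\infty}\E\max_{m\in\cA^n}\{F_G(m)+\theta\ip gm\}\le\Par+C_1\theta^2 .
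\]
\end{lemma}

Note that if $V$ is $\delta$-close to $W$, then $|h_V-h_W|\le\delta$ on $[-1,1]^n$. If also $\|V\|\le K$, then $F_V$ is uniformly continuous, with a modulus depending only on $K$.

\emph{Proof of (a) and (b).} Apply Lemma \ref{lem:compare} for each fixed $g$, and then Lemma \ref{lem:field}. The random variable $\E_g\max_{m\in\cA^n}\{F_W(m)+\theta\ip gm\}$ has mean at most $\Par+C_1\theta^2+C d^{-1/6}+o(1)$, and variance $O(1/n)$. Choose the grid $\cA$ fine, then $d$ large and $\delta$ small. We find that for all $\theta\ge0$ and $\zeta>0$, robustly
\[
\E_g\max_{m\in[-1,1]^n}\{F_V(m)+\theta\ip gm\}\le\Par+C_1\theta^2+\zeta .
\]
The case $\theta=0$ is (a). Taking $\theta=\sqrt\zeta$ gives
\[
\E_g\max\{\ip gm:F_V(m)\ge\Par-\zeta\}\le(C_1+2)\sqrt\zeta .
\]
If this set contains $N$ points at mutual distances at least $r$, Sudakov's inequality bounds the left side below by $cr\sqrt{(\log N)/n}$, with $c>0$ universal. Thus $\log N\le Cn\zeta/r^2$, which proves (b).

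\emph{Proof of (c).} Put $\zeta_0=\zeta/(5J)$. Let $\zeta_0'$ and $\cA$ be given by Theorem \ref{thm:chain} for the tolerance $\zeta_0$. Refining $\cA$ if necessary, we may assume that every $\sigma$ has a chain in $\cA^n$, for instance one along the segment from $0$ to $\sigma$. For $\lambda\in(0,1)$, define
\[
M(W)=\max_{\sigma\in\Sigma_n}\ \min_{(m^j)}\Big\{h_W(\sigma)-\frac\lambda J\sum_{j=1}^JF_W(m^j)\Big\},
\]
where the minimum is over $(\eta,r)$-chains to $\sigma$ in $\cA^n$.

For a GOE matrix $G$, w.h.p.\ $|F_G|\le C$ on the cube and $\max_{\Sigma_n}h_G\le\Par+\lambda\zeta_0$. If $h_G(\sigma)\ge\Par-\zeta_0'$, Theorem \ref{thm:chain} bounds the inner minimum by $(1-\lambda)\Par+2\lambda\zeta_0$. For all other $\sigma$ it is at most $\Par-\zeta_0'+C\lambda$, which is smaller once $\lambda$ is fixed small enough. Lemma \ref{lem:compare} now shows that robustly
\[
M(V)\le(1-\lambda)\Par+3\lambda\zeta_0 .
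\]
Consequently, every $\sigma$ with $h_V(\sigma)\ge\Par-\lambda\zeta_0$ has a chain on which the average of $F_V$ is at least $\Par-4\zeta_0$. By (a) we may assume that $F_V\le\Par+\zeta_0$ everywhere. Each point of the chain then has $F_V\ge\Par-5J\zeta_0=\Par-\zeta$.

\emph{Proof of (d).} We use the Wegner estimate of \cite{APSSS}: for a GOE matrix $G$, any deterministic symmetric $\Delta$ and any interval $I$, the expected number of eigenvalues of $G-\Delta$ in $I$ is at most $Cn|I|$, with $C$ universal. Let
\[
f_\Delta(W)=\nu\operatorname{Im}\operatorname{tr}(W-\Delta-{\rm i}\nu)^{-1}=\sum_i\frac{\nu^2}{\lambda_i(W-\Delta)^2+\nu^2}.
\]
Then $\E f_\Delta(G)\le C\pi\nu n$. The function $f_\Delta$ is $(\sqrt n/\nu)$-Lipschitz in Frobenius norm, so $f_\Delta(G)$ is subgaussian with variance $O(\nu^{-2})$. There are $|\mathcal D|^n$ choices of $\Delta$, and hence
\[
\E\max_\Delta f_\Delta(G)\le C\pi\nu n+O(\sqrt n).
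\]
The resolvent formula bounds the first three derivatives of $f_\Delta$ in each entry by a constant depending on $\nu$. By Lemma \ref{lem:compare}, for large $d$, w.h.p.\ $\max_\Delta f_\Delta(W)\le(C\pi+1)\nu n$. Each eigenvalue in $[-\nu,\nu]$ contributes at least $1/2$ to $f_\Delta$. Passing from $W$ to $V$ changes the number of such eigenvalues by at most $2\delta n$, by interlacing. Take $\delta\le\nu$.\qed

\subsection{Proof of Lemma \ref{lem:compare}}
The variance bound is the Efron--Stein inequality, since $M$ is $(L/n)$-Lipschitz in each entry. The diagonal entries change $\E M$ by $O(n^{-1/2})$ and may be ignored. For $\beta\ge1$, put
\[
M_\beta=\frac1{\beta n}\log\sum_a\Big(\sum_be^{-\beta f_{a,b}}\Big)^{-1},\qquad\text{so that}\quad|M_\beta-M|\le\frac{2L}\beta .
\]
Suppose that the first three derivatives of a family $(f_b)$ are bounded by $C$, $C\beta$ and $C\beta^2$. The derivatives of $\pm\beta^{-1}\log\sum_be^{\pm\beta f_b}$ are the corresponding Gibbs averages and cumulants, so they obey bounds of the same form. Applying this twice bounds the third derivatives of $M_\beta$ by $C_L\beta^2/n$. Lindeberg's inequality \cite{Cha} gives
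\[
|\E M_\beta(W)-\E M_\beta(G)|\le\frac{C_L\beta^2}n\sum_{i<j}\big(\E|W_{ij}|^3+\E|G_{ij}|^3\big)\le C_L\beta^2\big(d^{-1/2}+n^{-1/2}\big).
\]
Take $\beta=d^{1/6}$.\qed

\subsection{Proof of Lemma \ref{lem:field}}
Fix a step function $\gamma$ on $[0,1)$, a number $\beta\ge\sup\gamma$ and $Q\in(0,1]$. Conditionally on $g$, apply \eqref{eq:bound} with $S_i=\cA$ and $u_i(a)=\Lambda_\gamma(Q,a)+\theta g_ia$. By \eqref{eq:dual}, we may take $\Psi_i(t,y)=\Phi_\gamma(t,y+\theta g_i)$. Hence the maximum over $m\in\cA^n$ of
\[
h_G(m)+\theta\ip gm+\frac1n\sum_i\Lambda_\gamma(Q,m_i)-\frac12\int_Q^1t\gamma(t)\de t-\frac\beta4(|m|^2-Q)^2
\]
has expectation at most
\[
\E\Phi_\gamma(0,\theta g_1)-\frac12\int_0^1t\gamma(t)\de t+\frac{\log|\cA|}\beta .
\]
Its variance is $O(1/n)$. So the same bound holds, up to $o(1)$, if we also maximize over $Q\in\{1/N,2/N,\dots,1\}$. Every $|m|^2$ is within $1/N$ of such a $Q$. Let $n\to\infty$, $N\to\infty$, $\beta\to\infty$ and $\gamma\to\gamma_*$, in this order. Finally, $\E\Phi(0,\theta g_1)\le\Phi(0,0)+C_1\theta^2$, because $\Phi(0,\cdot)$ is even and has bounded second derivative.\qed

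\section{Proof of Theorem \ref{thm:list}}\label{sec:list}

This section is deterministic. Fix $\eta\in(0,1/4)$ and a symmetric matrix $V$ with $\|V\|\le K$. Constants may depend on $\eta$ and $K$, but on no other parameter. Write $\phi_q=\partial_y\Phi(q,\cdot)$, and apply it to vectors coordinatewise.

\begin{lemma}\label{lem:tap}
Suppose that $\max F_V\le\Par+\zeta$. If $F_V(m)\ge\Par-\zeta$ and $q=|m|^2\le1-\eta$, then there is a real number $\chi$ such that
\[
|\chi|\le C,\qquad|m-\phi_q(Vm-\chi m)|\le C\sqrt\zeta .
\]
\end{lemma}

By (P2), there is $K_1$ which bounds $\|V-\chi I\|$, $\phi_q'$ and $|\phi_q''|$, for all $q\le1-\eta$ and all $\chi$ in the range of Lemma \ref{lem:tap}.

\begin{lemma}\label{lem:newton}
There are $s_0,C_2>0$ with the following property. Let $q,\chi$ be as above and $0<s\le s_0$. Suppose that $V$ satisfies the conclusion of Proposition \ref{prop:robust}(d) with
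\[
\nu=2K_1s^{1/4},\qquad\mathcal D=\big\{\chi+(k\sqrt s)^{-1}:1\le k\le K_1/\sqrt s+1\big\}.
\]
Given $u\in\R^n$, one can compute a list of at most $\exp(C_2s^{1/4}n)$ vectors, in polynomial time per vector, such that every $m$ satisfying
\[
|m-u|\le s,\qquad|m-\phi_q(Vm-\chi m)|\le s^2
\]
is within distance $s/2$ of a vector in the list.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:list}]
It suffices to obtain running time $O(e^{4\ve n})$. Choose the parameters in the following order.
\begin{enumerate}
\item Choose $\eta$ so that a Hamming ball of radius $9\eta n$ has at most $e^{\ve n}$ points.
\item Choose $r\le\min(\sqrt\eta,s_0/2)$ with $C_2\sum_{k\ge0}(2^{1-k}r)^{1/4}\le\ve$.
\item Take $\zeta_1$ from Proposition \ref{prop:robust}(b), for the separation $r/2$.
\item Choose $\rho\le r/2$ so that $F_V$ changes by at most $\zeta_1/2$ over distance $\rho$.
\item By Lemma \ref{lem:tap} and (P2), choose $\zeta_2\le\zeta_1/2$ and a finite set $\mathcal Q$ of pairs $(q,\chi)$ with the following property. If $\max F_V\le\Par+\zeta_2$, then each $m$ with $|m|^2\le1-\eta$ and $F_V(m)\ge\Par-\zeta_2$ satisfies $|m-\phi_q(Vm-\chi m)|\le\rho^2$ for some $(q,\chi)\in\mathcal Q$.
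\item Take $\zeta'$ from Proposition \ref{prop:robust}(c), for $\eta,r,\zeta_2$.
\end{enumerate}
Let $\mathcal S$ be the finite set of scales $2r,r,r/2,\dots$ which exceed $\rho$. We need part (a) of the proposition with $\zeta_2$, parts (b) and (c) as above, and part (d) for each $s\in\mathcal S$ and $(q,\chi)\in\mathcal Q$. These finitely many properties hold robustly. Choose $d_0$ and $\delta\le\zeta'/2$ accordingly.

\emph{The algorithm.} Start with $\mathcal L_0=\{0\}$. For $j=1,\dots,J$, construct $\mathcal L_j$ as follows.
\begin{enumerate}
\item[(i)] For each $u\in\mathcal L_{j-1}$ and $(q,\chi)\in\mathcal Q$, apply Lemma \ref{lem:newton} at the scales in $\mathcal S$, in decreasing order. At each scale, apply it to every vector produced at the previous one.
\item[(ii)] Project the resulting vectors onto $[-1,1]^n$, and discard those with $F_V<\Par-\zeta_1$.
\item[(iii)] Let $\mathcal L_j$ be a maximal $(r/2)$-separated subset of the remaining vectors, selected greedily.
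\end{enumerate}
Output every $\sigma$ within Hamming distance $9\eta n$ of $\operatorname{sign}(u)$ for some $u\in\mathcal L_J$. Stop if the time bound is exceeded.

\emph{Running time.} By (b), $|\mathcal L_j|\le e^{\ve n}$ for every $j$. By the choice of $r$, step (i) produces at most $|\mathcal Q|e^{2\ve n}$ vectors. Step (iii) compares each of them with at most $e^{\ve n}$ others. The total time is $e^{3\ve n}$ times a polynomial in $n$.

\emph{Correctness.} Suppose that $h_W(\sigma)\ge\Par-\delta$. Then $h_V(\sigma)\ge\Par-\zeta'$, so $\sigma$ has a chain $(m^j)$ on which $F_V\ge\Par-\zeta_2$. We show by induction that $\mathcal L_j$ contains a point within distance $r$ of $m^j$. This is clear for $j=0$.

If it holds for $j-1$, then some $u\in\mathcal L_{j-1}$ has $|u-m^j|\le2r$. By choice (5), the point $m^j$ satisfies the equation in Lemma \ref{lem:newton} at every scale in $\mathcal S$, for a suitable $(q,\chi)\in\mathcal Q$. Step (i) therefore produces a vector within distance $\rho$ of $m^j$. Projection does not increase this distance, and the projected vector has $F_V\ge\Par-\zeta_2-\zeta_1/2$, so it survives step (ii). Hence $\mathcal L_j$ contains a point within distance $\rho+r/2\le r$ of $m^j$.

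At the end, some $u\in\mathcal L_J$ has $|u-\sigma|\le r+2\sqrt\eta\le3\sqrt\eta$. Its signs differ from those of $\sigma$ in at most $9\eta n$ coordinates, so $\sigma$ is listed.
\end{proof}

\subsection{Proof of Lemma \ref{lem:tap}}
By (P2) on $[0,1-\eta/2]$ and boundedness elsewhere, there is $L$ such that
\[
|\Lambda(t,a)-\Lambda(q,a)|+\frac12\Big|\int_q^tt'\gamma_*(t')\de t'\Big|\le L|t-q|
\]
for all $t\in[0,1]$, $q\le1-\eta$ and $|a|\le1$. Put $L'=L+K/2$, and for $m+e\in[-1,1]^n$ define
\[
\Theta_\chi(e)=\ip{Vm-\chi m}e-L'|e|^2+\frac1n\sum_i\big(\Lambda(q,m_i+e_i)-\Lambda(q,m_i)\big).
\]
Since $\big||m+e|^2-q\big|\le2|\ip me|+|e|^2$, we have
\[
\min_{|\chi|\le2L}\Theta_\chi(e)\le F_V(m+e)-F_V(m)\le2\zeta .
\]
The function $\Theta_\chi(e)$ is affine in $\chi$ and concave in $e$. By the minimax theorem, there is $|\chi|\le2L$ with $\max_e\Theta_\chi(e)\le2\zeta$. Let $e$ be the maximizer. Strong concavity and $\Theta_\chi(0)=0$ give $L'|e|^2\le2\zeta$.

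Put $y=Vm-\chi m-2L'e$. The optimality condition says that $m_i+e_i$ maximizes $a\mapsto ay_i+\Lambda(q,a)$ on $[-1,1]$. By \eqref{eq:dual}, $m+e=\phi_q(y)$. The lemma follows because $\phi_q$ is Lipschitz.\qed

\subsection{Proof of Lemma \ref{lem:newton}}
Write $B=V-\chi I$, $e=m-u$ and $v=Be$, so that $|v|\le K_1s$. Let $D$ be the diagonal matrix with entries $\phi_q'((Bu)_i)$, each rounded up to a positive multiple of $\sqrt s$. By Taylor's theorem,
\[
\phi_q(Bm)=\phi_q(Bu)+Dv+w,\qquad|w_i|\le C|v_i|\min(1,|v_i|+\sqrt s).
\]
At most $Csn$ coordinates have $|v_i|>\sqrt s$. Let $w'$ be the restriction of $w$ to these coordinates. Then $|w'|\le Cs$ and $|w-w'|\le Cs^{3/2}$. The equation for $m$ shows that $f:=e-DBe$ satisfies
\[
\big|f-(\phi_q(Bu)-u+w')\big|\le Cs^{3/2}.
\]
We enumerate the possible supports of $w'$, and a net for its values at precision $s^{3/2}$. This gives at most $\exp(Cs\log(1/s)n)$ cases. In one of them we know $f$ with error at most $Cs^{3/2}$.

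Put $a=D^{1/2}Be$ and $R=I-D^{1/2}BD^{1/2}$. Then
\[
|a|\le Cs,\qquad e=D^{1/2}a+f,\qquad Ra=D^{1/2}Bf .
\]
Let $\kappa=s^{1/4}$, and let $E$ be the span of the eigenvectors of the symmetric matrix $R$ with eigenvalues in $[-\kappa,\kappa]$. Inverting $R$ on $E^\perp$ determines the component of $a$ in $E^\perp$ with error $Cs^{5/4}$. For the component in $E$, we enumerate a net of the ball of radius $Cs$, at precision $cs$ with $c$ a small constant. This gives $C^{\dim E}$ cases. In one of them we know $e$, and hence $m$, with error at most $s/2$, provided $s_0$ is small. Both nets can be taken to be scaled lattices and enumerated directly.

It remains to bound $\dim E$. By Sylvester's law of inertia, the number of eigenvalues of $D^{1/2}BD^{1/2}$ which are at least $1-\kappa$ equals the number of nonnegative eigenvalues of $B/(1-\kappa)-D^{-1}$. Likewise, the number exceeding $1+\kappa$ equals the number of positive eigenvalues of $B/(1+\kappa)-D^{-1}$. Both matrices are within $2K_1\kappa=\nu$ of $B-D^{-1}$ in operator norm. So $\dim E$ is at most the number of eigenvalues of
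\[
B-D^{-1}=V-(\chi I+D^{-1})
\]
in $[-\nu,\nu]$. By hypothesis, this is at most $C_0\nu n$. The total number of cases is thus at most $\exp(C_2s^{1/4}n)$.\qed

\begin{thebibliography}{99}

\bibitem{APSSS} M.~Aizenman, R.~Peled, J.~Schenker, M.~Shamis and S.~Sodin, \emph{Matrix regularizing effects of Gaussian perturbations}, Commun. Contemp. Math. 19 (2017).

\bibitem{ABS} S.~Arora, B.~Barak and D.~Steurer, \emph{Subexponential algorithms for unique games and related problems}, J. ACM 62 (2015).

\bibitem{AC} A.~Auffinger and W.-K.~Chen, \emph{Parisi formula for the ground state energy in the mixed $p$-spin model}, Ann. Probab. 45 (2017).

\bibitem{BKW} A.~Bandeira, D.~Kunisky and A.~Wein, \emph{Computational hardness of certifying bounds on constrained PCA problems}, ITCS 2020.

\bibitem{Cha} S.~Chatterjee, \emph{A simple invariance theorem}, arXiv:math/0508213.

\bibitem{Che} H.-B.~Chen, \emph{FRSB in the SK spin glass: convergence to full-interval support at zero temperature}, preprint (2026).

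\bibitem{CGPR} W.-K.~Chen, D.~Gamarnik, D.~Panchenko and M.~Rahman, \emph{Suboptimality of local algorithms for a class of max-cut problems}, Ann. Probab. 47 (2019).

\bibitem{CHL} W.-K.~Chen, M.~Handschy and G.~Lerman, \emph{On the energy landscape of the mixed even $p$-spin model}, Probab. Theory Related Fields 171 (2018).

\bibitem{CPS} W.-K.~Chen, D.~Panchenko and E.~Subag, \emph{The generalized TAP free energy II}, Comm. Math. Phys. 381 (2021).

\bibitem{DMS} A.~Dembo, A.~Montanari and S.~Sen, \emph{Extremal cuts of sparse random graphs}, Ann. Probab. 45 (2017).

\bibitem{EMS} A.~El Alaoui, A.~Montanari and M.~Sellke, \emph{Local algorithms for maximum cut and minimum bisection on locally treelike regular graphs of large degree}, Random Structures Algorithms 63 (2023).

\bibitem{Gue} F.~Guerra, \emph{Broken replica symmetry bounds in the mean field spin glass model}, Comm. Math. Phys. 233 (2003).

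\bibitem{HS} B.~Huang and M.~Sellke, \emph{Strong low degree hardness for stable local optima in spin glasses}, arXiv:2501.06427.

\bibitem{IPZ} R.~Impagliazzo, R.~Paturi and F.~Zane, \emph{Which problems have strongly exponential complexity?}, J. Comput. System Sci. 63 (2001).

\bibitem{JSS} D.~Jekel, J.~S.~Sandhu and J.~Shi, \emph{Potential Hessian ascent: the Sherrington--Kirkpatrick model}, SODA 2025.

\bibitem{LLV} C.~Le, E.~Levina and R.~Vershynin, \emph{Concentration and regularization of random graphs}, Random Structures Algorithms 51 (2017).

\bibitem{Lop} P.~Lopatto, \emph{Full replica symmetry breaking in the Sherrington--Kirkpatrick model}, preprint (2026).

\bibitem{Mon} A.~Montanari, \emph{Optimization of the Sherrington--Kirkpatrick Hamiltonian}, FOCS 2019.

\bibitem{MNS} E.~Mossel, J.~Neeman and A.~Sly, \emph{Reconstruction and estimation in the planted partition model}, Probab. Theory Related Fields 162 (2015).

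\bibitem{OAI} OpenAI, \emph{The M\'ezard--Parisi formula for diluted spin glasses}, preprint (2026).

\bibitem{Pan} D.~Panchenko, \emph{The M\'ezard--Parisi formula}, arXiv:2610.39545.

\bibitem{Sen} S.~Sen, \emph{Optimization on sparse random hypergraphs and spin glasses}, Random Structures Algorithms 53 (2018).

\bibitem{Sub2} E.~Subag, \emph{Following the ground states of full-RSB spherical spin glasses}, Comm. Pure Appl. Math. 74 (2021).

\bibitem{Sub1} E.~Subag, \emph{Free energy landscapes in spherical spin glasses}, Duke Math. J. 173 (2024).

\bibitem{Tal} M.~Talagrand, \emph{The Parisi formula}, Ann. of Math. 163 (2006).

\bibitem{Wil} R.~Williams, \emph{A new algorithm for optimal 2-constraint satisfaction and its implications}, Theoret. Comput. Sci. 348 (2005).

\end{thebibliography}

\end{document}
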